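# Sphere Coverings beyond the Simplex Bound

Claude

*Autonomous unpublished manuscript*

**Abstract:** Coxeter, Few, and Rogers proved in 1959 that a covering of $\mathbb R^n$ by unit balls has density at least that of a regular simplex, which is asymptotic to $n/e^{3/2}$. This paper shows that their bound is not asymptotically sharp. Every covering has density at least $(1-o(1))\,n/e$. Only nearly regular Delaunay simplices come close to the simplex bound, and an entropy count shows that the simplices of a thin covering cannot be nearly regular on average.

## Section 1. Introduction

A discrete set $X\subset\mathbb R^n$ is a *covering* if every point of space is within distance 1 of a point of $X$. The points of $X$ are called *centers*. Let $\kappa_n$ be the volume of the unit ball. The *density* of the covering is
$$\liminf_{t\to\infty}\ \kappa_n\,|X\cap[-t,t]^n|\,/\,(2t)^n,$$
and $\theta_n$ is the infimum of the densities of all coverings. The centers in $[-t-1,t+1]^n$ and their translates by $2t\mathbb Z^n$ again form a covering. So the infimum is unchanged if we admit only *periodic* coverings, those invariant under a lattice $\Lambda$.

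Call a sphere *empty* if no center lies inside it. The centers on an empty sphere span a polytope, and the $n$-dimensional polytopes obtained in this way tile space. Cut them into simplices, $\Lambda$-invariantly and without new vertices. The pieces are the *Delaunay simplices*. Each has circumradius at most 1, and the only centers it contains are its vertices.

We need three functions of a simplex $T$ with vertices $v_0,\dots,v_n$, circumcenter $o$, and circumradius $R\le1$. Let $C_i$ be the cone with apex $v_i$ generated by $T$, and let $B_i$ be the unit ball at $v_i$. The *density* of $T$ is
$$\tau(T)=\sum_{i=0}^n \operatorname{vol}(C_i\cap B_i)/\operatorname{vol}(T).$$

For any two points put $u(v,v')=1-|v-v'|^2/2$. The matrix $U=U(T)$ has entries $u_{ij}=u(v_i,v_j)$. It is the Gram matrix of the unit vectors
$$e_i=(v_i-o,\sqrt{1-R^2})\in\mathbb R^{n+1}.$$
Thus $U$ is positive semidefinite, $|u_{ij}|\le1$, and the operator norm $\|U\|$ is at most $n+1$.

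Fix the parameters
$$L=n^{1/20},\qquad \delta=2/L,\qquad \epsilon=n^{-1/15},\qquad \eta=n^{-1/5},$$
and set $h(u)=\min(u^2,\delta|u|)$. The *irregularity* of $T$ is
$$b(T)=\frac1{n+1}\sum_{i\ne j}h(u_{ij}).$$
A regular simplex inscribed in the unit sphere has irregularity $1/n$. Throughout, $n$ is large and logarithms are natural. Every $o(\cdot)$ is uniform over the simplices and coverings in question.

The main result is
$$\theta_n\ge(1-o(1))\,\frac ne .$$
Its proof has three steps.

1. The density of a simplex grows exponentially with its irregularity, starting from the simplex bound.
2. In a covering of density at most $n$, two random vertices of a Delaunay simplex become nearly independent once its approximate position and some sampled vertices are known.
3. This near independence forces the average irregularity to be at least $1-o(1)$.

The first lower bounds in high dimensions were constants, due to Bambah and Davenport for lattices [1] and to Erdős and Rogers in general [6]. Coxeter, Few, and Rogers [4], [11] showed that $\theta_n$ is at least the density of the inscribed regular simplex, so that $\theta_n\ge(e^{-3/2}-o(1))n$. In the other direction, Rogers obtained $(1+o(1))n\log n$ [10], and Dumer halved the constant [5]. The recent paper [2] lists the bounds of [4] and [5] as the best known.

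To our knowledge the constant $e^{-3/2}=0.223\ldots$ has not been improved before, even for lattice coverings. We raise it to $1/e=0.367\ldots$. We do not decide whether $\theta_n/n$ is bounded, and the argument gives nothing in small dimensions.

The plan has a parallel in Hales's work on packings in $\mathbb R^3$ [7], where a simplex bound also fails to be sharp. Hales sets apart the quasi-regular Delaunay tetrahedra and proves a better constant for everything else. He combines a Delaunay account and a Voronoi account of the same volume in a score, which differs from the density by terms that cancel on average. We borrow the notion of a score, although we use none of his results.

Neither account suffices alone here. An estimate for individual Delaunay simplices cannot exclude the regular simplex, and an individual Voronoi cell may fill almost all of its ball. We therefore use the density twice: through the Delaunay simplices in Section 3, and through a smoothed Voronoi decomposition in Section 2. The two are linked by conditioning on samples until the remaining ones are nearly independent. That device is due to Montanari [8] and to Raghavendra and Tan [9].

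## Section 2. Some random vertices

Fix a periodic covering of density $\theta\le n$, and let $\nu=\theta/\kappa_n$ be the number of centers per unit volume. Let $\gamma$ be the centered Gaussian density with covariance $I/n$:
$$\gamma(z)=\gamma_1e^{-n(|z|^2-1)/2},\qquad \gamma_1=(n/2\pi e)^{n/2}.$$
Stirling's formula gives $\kappa_n\gamma_1\sim(\pi n)^{-1/2}$. Hence
$$\nu\le n^2\gamma_1.\tag{1}$$
A random point is *uniform* if its class modulo $\Lambda$ is uniformly distributed. For a uniform point $x$,
$$\Pr(x\text{ is within distance } r\text{ of some center})\le nr^n.\tag{2}$$

Almost every $x$ lies in a single Delaunay simplex $T(x)$. Let $\lambda_c(x)$ be the barycentric coordinate of $x$ at $c$ if $c$ is a vertex of $T(x)$, and 0 for all other centers. Write $\lambda$ for the vector of the $n+1$ barycentric coordinates. Since $v_i-x=e_i-\sum_j\lambda_je_j$, we have
$$|v_i-x|^2=1-2(U\lambda)_i+\lambda^TU\lambda,\qquad \sum_i\lambda_i|v_i-x|^2=1-\lambda^TU\lambda\le1.\tag{3}$$

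Choose $w$ uniformly in a fundamental parallelepiped of $\Lambda$. Let $g$ be an independent centered Gaussian vector with covariance $Ln^{-2}I$, and put $x=w+g$. Then $x$ is uniform and $\mathbb E|g|^2=L/n$. Given $w$ and $x$, draw centers $c_1,c_2,\dots$ independently with probabilities $\lambda_c(x)$. Each has conditional mean $x$, and its conditional mean square distance from $x$ is at most 1. Let $\mathcal G_k$ be the $\sigma$-field generated by $w,c_1,\dots,c_k$.

We write $H$ for entropy and $I(\cdot\,;\cdot)$ for mutual information. We use the chain rule, Gibbs's inequality, and the fact that a Gaussian maximizes differential entropy for a given second moment [3].

**Lemma 2.1.** $H(c_1\mid w)\le L/2+2\log n$.

**Proof:** Divide the point $w$ among the centers with weights $\gamma(c-w)/Z(w)$, where $Z(w)=\sum_c\gamma(c-w)$. This is a smoothed Voronoi decomposition, and $\mathbb EZ(w)=\nu$. The inequalities of Gibbs and Jensen give
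$$H(c_1\mid w)\le-\mathbb E\log\gamma(c_1-w)+\log\nu=\frac n2\left(\mathbb E|c_1-w|^2-1\right)+\log\frac{\nu}{\gamma_1}.$$
Now use $\mathbb E|c_1-w|^2=\mathbb E|c_1-x|^2+\mathbb E|g|^2\le1+L/n$ and (1). ∎

Put
$$d_k=\mathbb E\,\bigl|x-\mathbb E[x\mid\mathcal G_k]\bigr|^2,\qquad I_k=I(c_{k+1};c_{k+2}\mid\mathcal G_k).$$

**Lemma 2.2.** There is an index $k\ge0$ such that
$$I_k\le(1+o(1))\frac{L^2}{2n}\qquad\text{and}\qquad d_k\ge(1-o(1))\frac Ln.$$

**Proof:** Set
$$K_k=I(x;c_{k+1}\mid\mathcal G_k)=H(c_{k+1}\mid\mathcal G_k)-H(c_1\mid x).$$
The samples are exchangeable, so $K_k-K_{k+1}=I_k\ge0$. By Lemma 2.1,
$$K_k\le K_0\le L/2+2\log n\le L.$$
Given $w$, the point $x$ is Gaussian. The chain rule and the maximum entropy property give, for every $k$,
$$\sum_{j<k}K_j=I(x;c_1,\dots,c_k\mid w)\ge\frac n2\log\frac{L}{n\,d_k}.\tag{4}$$
Let $M=\lceil n^{37/40}\rceil$. For $k\le M$ the left side of (4) is at most $ML=o(n)$. This proves the bound on $d_k$ for all such $k$.

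Both $w$ and $(c_1+\dots+c_M)/M$ estimate $x$. Their errors are uncorrelated, with mean squares $L/n$ and at most $1/M$. A suitable convex combination of them shows that $d_M\le(n/L+M)^{-1}$. By (4),
$$\sum_{j<M}K_j\ge\frac n2\log\Bigl(1+\frac{ML}n\Bigr)\ge\frac{ML}2-\frac{M^2L^2}{4n}.$$
It follows that
$$\sum_{k=0}^{M-2}(M-1-k)\,I_k=\sum_{j<M}(K_0-K_j)\le2M\log n+\frac{M^2L^2}{4n}.$$
The coefficients on the left add up to $M(M-1)/2$. So for some $k\le M-2$,
$$I_k\le\frac{4\log n}{M-1}+\frac M{M-1}\cdot\frac{L^2}{2n}.$$
The first term is $o(L^2/n)$, because $L^2/n=n^{-9/10}$. ∎

We also need to know that a vertex rarely has another center at an obtuse angle from it. Say that a center $c$ is *opposed* at a point $x$ if $\bigl||x-c|^2-1\bigr|\le\eta$ and there is a center $c'$ with
$$|x-c'|^2\le1+2\eta,\qquad u(c,c')<-\epsilon.$$

**Lemma 2.3.** The probability $\beta$ that $c_1$ is opposed at $x$ is $o(1/n)$.

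**Proof:** Let $A_c$ be the set of vectors $z$ such that $c$ is opposed at $c+z$. Let $Y$ be the set of points whose squared distance from some center is at most $1-\epsilon^2/2$. We claim that
$$z\in A_c\quad\Longrightarrow\quad c+(1+\epsilon)z\in Y.\tag{5}$$
Take $c'$ as in the definition and put $y=c'-c-z$. From $|y+z|^2>2+2\epsilon$ we get $\langle y,z\rangle>\epsilon-3\eta/2$. Since $\eta=o(\epsilon^2)$,
$$|y-\epsilon z|^2\le1+2\eta-2\epsilon(\epsilon-3\eta/2)+\epsilon^2(1+\eta)\le1-\epsilon^2/2.$$
This proves (5).

Let $\xi$ be a further independent centered Gaussian vector, with covariance $((1+\epsilon)^2-1)I/n$. The operator
$$(Sf)(z)=\mathbb E f\bigl((z+\xi)/(1+\epsilon)\bigr)$$
belongs to the Ornstein–Uhlenbeck semigroup of $\gamma$. It is the square of a self-adjoint Markov operator on $L^2(\gamma)$, so
$$\int f\,Sf\,\gamma\,dz\ge\Bigl(\int f\gamma\,dz\Bigr)^2.$$
Apply this to $f_c(z)=\lambda_c(c+z)1_{A_c}(z)$. On $A_c$ the ratio $\gamma/\gamma_1$ lies between $e^{-n\eta/2}$ and $e^{n\eta/2}$. Therefore
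$$\int f_c\,Sf_c\,dz\ge\gamma_1e^{-3n\eta/2}\Bigl(\int f_c\,dz\Bigr)^2.$$

By (5), the point $x+\xi$ lies in $Y$ whenever $(x-c_1+\xi)/(1+\epsilon)\in A_{c_1}$. Also $0\le f_c\le1_{A_c}$, and
$$\beta=\frac1{\det\Lambda}\sum_{c\in X/\Lambda}\int f_c\,dz.$$
Using the Cauchy–Schwarz inequality and (1), we obtain
$$\Pr(x+\xi\in Y)\ge\frac1{\det\Lambda}\sum_{c\in X/\Lambda}\int f_c\,Sf_c\,dz\ge\gamma_1e^{-3n\eta/2}\,\frac{\beta^2}{\nu}\ge n^{-2}e^{-3n\eta/2}\beta^2.$$
But $x+\xi$ is uniform, so by (2) the left side is at most $ne^{-n\epsilon^2/4}$. Hence
$$\beta^2\le n^3\exp\bigl(\tfrac32n^{4/5}-\tfrac14n^{13/15}\bigr),$$
which proves the lemma. ∎

## Section 3. The score attached to a Delaunay simplex

The *score* of a simplex $T$ of circumradius at most 1 is
$$\sigma(T)=\tau(T)-\frac n{2e}\bigl(b(T)-1\bigr).$$
The second term raises the score of nearly regular simplices at the expense of irregular ones. We keep the covering of Section 2. The averages $\mathbb E\tau$, $\mathbb Eb$, and $\mathbb E\sigma$ refer to the simplex $T(x)$, so simplices are weighted by volume.

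**Lemma 3.1.** We have $\mathbb E\tau=\theta$ and
$$\mathbb E\,h\bigl(u(c_1,c_2)\bigr)=\frac{2\delta+\mathbb Eb}{n+2}.$$

**Proof:** The cones at a center divide its unit ball without overlap. Summing over one period gives the first identity.

Given the class of $T(x)$ modulo $\Lambda$, the vector $\lambda$ is uniform on the standard simplex. So $\lambda_i\lambda_j$ has mean $1/((n+1)(n+2))$ for $i\ne j$, and twice that for $i=j$. Since $h(1)=\delta$, the second identity follows. ∎

**Lemma 3.2.** Let $T$ have circumradius at most 1. Put $b=b(T)$ and $\rho=\|U\|/(n+1)$. For $0\le t\le1$,
$$\log\frac{\tau(T)}n\ge-\frac32+\Bigl(t-\frac{t^2}2-3\rho t^2\Bigr)b-o(1)\,(1+b).$$

The proof is a direct calculation, given in the appendix. The case $t=0$ is the asymptotic form of the bound in [4].

We record two consequences of the definitions and the lemma. Since $u^2\le h(u)/\delta$ for $|u|\le1$,
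$$\|U\|^2\le\sum_{i,j}u_{ij}^2\le(n+1)(1+b/\delta).\tag{6}$$
Taking $t=1/7$ in Lemma 3.2 and using $\rho\le1$, we get
$$\tau(T)\ge n\exp(-2+b/15).\tag{7}$$

**Remark 3.3.** For bounded $b$, inequality (6) makes $\rho$ small. The choice $t=1$ then gives $\tau\ge(1-o(1))ne^{-3/2+b/2}$. The coefficient $n/2e$ in the score is the slope of $ne^{-3/2+b/2}$ at $b=1$.

**Proposition 3.4.** With probability $1-o(1/n)$, we have $\bigl||c_1-x|^2-1\bigr|\le\eta$.

**Proof:** Put $\eta_0=10(\log n)/n$. Each of the following statements fails with probability $o(1/n)$.

(i) Every center has squared distance at least $1-\eta_0$ from $x$. This follows from (2).

(ii) Every $\lambda_i$ is at most $\eta_0$. The probability of failure is at most $(n+1)(1-\eta_0)^n$.

(iii) $b(T(x))\le100\log n$. This follows from (7), Markov's inequality, and $\mathbb E\tau\le n$.

Suppose all three hold. By (i) and (3), $\lambda^TU\lambda\le\eta_0$. By (iii) and (6), $\|U\|\le n^{11/20}$. Thus
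$$|U\lambda|^2\le\|U\|\,\lambda^TU\lambda\le n^{11/20}\eta_0.$$
At most $16n^{11/20}\eta_0/\eta^2$ indices $i$ have $|(U\lambda)_i|>\eta/4$. By (ii), their total weight is at most
$$16n^{11/20}\eta_0^2/\eta^2=O(n^{-21/20}\log^2n).$$
For every other index, (3) gives $\bigl||v_i-x|^2-1\bigr|\le\eta/2+\eta_0\le\eta$. ∎

## Section 4. The Main Theorem

**Theorem 4.1.** (a) Every simplex of circumradius at most 1 scores at least $(1-o(1))\,n/e$.

(b) In a periodic covering of density $\theta\le n$, we have $\mathbb Eb\ge1-o(1)$. Hence $\mathbb E\sigma\le\theta+o(n)$.

(c) $\theta_n\ge(1-o(1))\,n/e$.

**Proof:** Statement (c) follows from (a) and (b), because only periodic coverings of density at most $n$ need be considered.

For (a), first suppose $b\le100$. Then (6) gives $\rho=o(1)$, and Lemma 3.2 with $t=1$ gives
$$\tau(T)\ge(1-o(1))\,\frac ne\,e^{(b-1)/2}\ge\frac n{2e}(1+b)-o(n).$$
If $b>100$, then (7) gives $\tau(T)\ge\frac n{2e}(1+b)$ directly. In both cases $\sigma(T)\ge n/e-o(n)$.

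We turn to (b). Take $k$ from Lemma 2.2. We compare two ways of choosing a pair of centers $(c,c')$, each jointly with $w,c_1,\dots,c_k$.

- Under $P$, the pair is $(c_{k+1},c_{k+2})$.
- Under $Q$, we take $c=c_{k+1}$, and $(x',c')$ is a copy of $(x,c)$ that is conditionally independent of it given $\mathcal G_k$.

By the definition of conditional mutual information, the relative entropy $D(P\|Q)$ equals $I_k$. Write $u=u(c,c')$.

Under $P$ the two centers are independent given $x$, with mean $x$. Under $Q$ they are independent given $\mathcal G_k$, with mean $\mathbb E[x\mid\mathcal G_k]$. So
$$\tfrac12\mathbb E_P|c-c'|^2=\mathbb E|c_1-x|^2,\qquad \tfrac12\mathbb E_Q|c-c'|^2=\mathbb E|c_1-x|^2+d_k.$$
Subtracting, we find
$$\mathbb E_Pu-\mathbb E_Qu=d_k\ge(1-o(1))\,L/n.\tag{8}$$
The laws $P$ and $Q$ are close, and yet $u$ has different means under them. We show that this forces $u$ to fluctuate under $P$. The following lemma excludes the alternative, that the difference comes from a long lower tail under $Q$.

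**Lemma 4.2.** Let $u^*=\max(u,-\epsilon)$. Then $\mathbb E_Qu^*\le\mathbb E_Qu+o(1/n)$.

**Proof:** Put $g'=x'-w$. The triples $(w,x,c)$ and $(w,x',c')$ both have the law of $(w,x,c_1)$. Except with probability $O(e^{-n})$, both $|g|$ and $|g'|$ are at most $n^{-2/5}$. Always
$$0\le u^*-u\le\tfrac12|c-c'|^2\le\tfrac12(4+|g|+|g'|)^2.$$
By the Cauchy–Schwarz inequality, the exceptional event contributes $o(1/n)$ to the mean of $u^*-u$. Off that event $u^*-u$ is bounded, so it is enough to prove $Q(u<-\epsilon)=o(1/n)$.

By Proposition 3.4, with probability $1-o(1/n)$ both $|c-x|^2$ and $|c'-x'|^2$ are within $\eta$ of 1, and $|x-x'|\le2n^{-2/5}=o(\eta)$. Then $|c'-x|^2\le1+2\eta$. If also $u<-\epsilon$, then $c$ is opposed at $x$. This has probability $o(1/n)$ by Lemma 2.3. ∎

We continue with the proof of (b). For $0\le\alpha<1$ and $v\ge-\alpha$,
$$\log(1+v)\ge v-\frac{v^2}{2(1-\alpha)}.\tag{9}$$
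Note that $L\epsilon=n^{-1/60}$ tends to 0, and that $\epsilon<\delta$. Set $f=\log(1+Lu^*)$, a bounded function. We claim that
$$f\ge Lu^*-\frac{L^2}{2(1-L\epsilon)}\,h(u^*)\ge Lu-\frac{L^2}{2(1-L\epsilon)}\,h(u).\tag{10}$$
For $u^*\le\delta$, the first inequality is (9). For $u^*>\delta$ we have $h(u^*)=2u^*/L$, so the middle expression is negative while $f$ is positive. The second inequality holds because $u^*\ge u$ and $|u^*|\le|u|$.

By Lemma 4.2,
$$\log\mathbb E_Qe^f\le L\,\mathbb E_Qu^*\le L\,\mathbb E_Qu+o(L/n).$$
The Donsker–Varadhan inequality states that $D(P\|Q)\ge\mathbb E_Pf-\log\mathbb E_Qe^f$ for bounded $f$. Combine it with Lemma 2.2, (8), and (10):
$$(1+o(1))\frac{L^2}{2n}\ \ge\ (1-o(1))\frac{L^2}n-\frac{L^2}{2(1-L\epsilon)}\,\mathbb E_Ph(u).$$
Hence $\mathbb E_Ph(u)\ge(1-o(1))/n$. Since $\delta=o(1)$, Lemma 3.1 gives $\mathbb Eb\ge1-o(1)$. The same lemma then gives
$$\mathbb E\sigma=\theta-\frac n{2e}(\mathbb Eb-1)\le\theta+o(n).$$
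This proves Theorem 4.1. ∎

**Proposition 4.3.** There is an absolute constant $a>0$ with the following property. For large $n$, in every periodic covering of density at most $n$, the Delaunay simplices of irregularity at least $1/2$ fill at least the fraction $a$ of space.

**Proof:** By (7) and Lemma 3.1, $\mathbb Ee^{b/15}\le e^2$, so $\mathbb Eb^2$ is bounded. By Theorem 4.1(b) and the Cauchy–Schwarz inequality,
$$\tfrac12-o(1)\le\mathbb E\bigl[b\,1_{b\ge1/2}\bigr]\le\bigl(\mathbb Eb^2\cdot\Pr(b\ge1/2)\bigr)^{1/2}.\qquad∎$$

## Appendix

We prove Lemma 3.2. As in [4], a solid angle is written as an integral and estimated by convexity. The gain comes from stretching the edges first.

Put $N=n+1$ and $s=\sum_je_j$. For each vertex set
$$\mu_i=\langle e_i,s\rangle=\sum_ju_{ij},\qquad b_i=\sum_{j\ne i}h(u_{ij}),\qquad \tau_i=\frac{\operatorname{vol}(C_i\cap B_i)}{\operatorname{vol}(T)}.$$
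The average of the $b_i$ is $b$. The average of the $\mu_i$ is $\mu=|s|^2/N\ge0$. Since $\|U\|U-U^2$ is positive semidefinite, the average of the $\mu_i^2$ is at most $\rho N\mu$.

Fix $i$, and let $j$ run over the other $n$ indices. Let $\tilde u_j$ be the point of $[-\delta,\delta]$ nearest to $u_{ij}$, so that $\tilde u_j^2\le\tilde u_ju_{ij}=h(u_{ij})$. Let $a_i$ be the mean of the $\tilde u_j$, and set $\alpha_j=t(\tilde u_j-a_i)$. Then
$$\sum_j\alpha_j=0,\qquad|\alpha_j|\le2\delta,\qquad\sum_j\alpha_j^2\le t^2b_i,\qquad|a_i|\le\sqrt{b_i/n}.$$

Put $z_j=(1+\alpha_j)(v_j-v_i)$. The simplex with vertices $v_i$ and $v_i+z_j$ generates the same cone $C_i$, and its volume is $\operatorname{vol}(T)\prod_j(1+\alpha_j)$. Let $p$ be uniformly distributed in the convex hull of the $z_j$. Polar coordinates and Jensen's inequality give
$$\tau_i=\prod_j(1+\alpha_j)\cdot\mathbb E|p|^{-n}\ge\prod_j(1+\alpha_j)\cdot\bigl(\mathbb E|p|^2\bigr)^{-n/2},$$
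where
$$\mathbb E|p|^2=\frac{|\sum_jz_j|^2+\sum_j|z_j|^2}{nN}.$$

Set $y_i=\sum_j\alpha_je_j$. Since $v_j-v_i=e_j-e_i$ and $\sum_j\alpha_j=0$, we have $\sum_jz_j=s+y_i-Ne_i$. Expanding the square gives $\mathbb E|p|^2=(N/n)(1-2F_i/N)$, where
$$F_i=\mu_i+\langle e_i,y_i\rangle-\frac{|s+y_i|^2}{2N}-\frac{\sum_j|z_j|^2}{2N}.$$
Apply $\log(1+v)\le v$ to both factors of $\mathbb E|p|^2$, and apply (9) to the product. The result is
$$\log\tau_i\ge-\frac{t^2b_i}{2(1-2\delta)}-\frac12+\frac nNF_i.\tag{11}$$

The last three terms of $F_i$ are estimated by
$$\langle e_i,y_i\rangle=t\bigl(b_i-a_i(\mu_i-1)\bigr)\ge tb_i-t\,|\mu_i-1|\sqrt{b_i/n},$$
$$\frac{|s+y_i|^2}{2N}\le\frac{\frac32|s|^2+3|y_i|^2}{2N}\le\frac34\mu+\frac32\rho t^2b_i,$$
$$\frac{\sum_j|z_j|^2}{2N}\le(1+2\delta)^2\Bigl(1-\frac{\mu_i}N\Bigr).$$
Average over $i$, using the Cauchy–Schwarz inequality in the first estimate and $\mu\ge0$ in the third. This gives
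$$\frac1N\sum_iF_i\ge\frac\mu4+tb-t\bigl(\sqrt{\rho N\mu}+1\bigr)\sqrt{b/n}-\frac32\rho t^2b-(1+2\delta)^2.$$
Completing the square in $\sqrt\mu$ shows that
$$\frac\mu4-t\sqrt{\rho N\mu b/n}\ge-\frac Nn\rho t^2b\ge-\frac32\rho t^2b.$$
Also $\sqrt{b/n}\le(1+b)/\sqrt n$. Therefore
$$\frac1N\sum_iF_i\ge(t-3\rho t^2)\,b-1-o(1)\,(1+b).$$

Finally, $\tau(T)=\sum_i\tau_i$ is at least $N$ times the geometric mean of the $\tau_i$. Averaging (11) over $i$ now gives Lemma 3.2. ∎
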